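\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\E}{\mathbb{E}}
\let\Pr\relax
\DeclareMathOperator{\Pr}{\mathbb{P}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Polynomial Threshold Functions: Approximate Inverses and Bounded Independence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how much independence is needed to fool the sign of a degree-$d$ real polynomial with error $\eps$, and prove two results.

The first is that $k$-wise independence suffices on the boolean cube for $k=2^{O(d)}\eps^{-2}\log^3(1/\eps)$, with no assumption on the polynomial. For each fixed $d$ this is optimal up to logarithmic factors. In earlier bounds the exponent of $1/\eps$ grew with $d$, and it was $8$ or more already for $d=2$.

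The second is that the dependence on $d$ is polynomial under a weak anti-concentration assumption. Consequently $\tilde O(d^5/\eps^2)$ matching moments fool every degree-$d$ threshold function of Gaussians, and polylogarithmic independence fools a majority of $\mathrm{AC}^0$ circuits with constant error.

Both results come from one approximation lemma: a low-degree polynomial without zeros has an approximate inverse whose degree is logarithmic in the ratio of its norm to its smallest absolute value. The proof counts dimensions on a random subcube.
\end{abstract}

\section{Introduction}

A degree-$d$ \emph{polynomial threshold function} (PTF) is a function
$$h(x)=\sgn(p(x)),\qquad x\in\{-1,1\}^n,$$
where $p$ is a real polynomial of degree at most $d$ and $\sgn(0)=1$. We say that $k$-wise independence \emph{$\eps$-fools} $h$ if every $k$-wise independent distribution $\mu$ satisfies
$$\big|\Pr_\mu[h=1]-\Pr_U[h=1]\big|\le\eps,$$
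where $U$ is the uniform distribution. Our goal is to bound the smallest such $k$. Throughout, $d\ge1$, $0<\eps\le1/2$, and implied constants are absolute unless they carry a subscript.

\paragraph{Fooling general PTFs.}
For $d=1$, Diakonikolas et al.~\cite{DGJSV} showed that $k=O(\eps^{-2}\log^2(1/\eps))$ is enough, and Benjamini et al.~\cite{BGP} showed that $k=\Omega(\eps^{-2}/\log(1/\eps))$ is needed. Ben-Eliezer, Lovett and Yadin~\cite{BLY} treated degree-$d$ polynomials of the form $G(g_1,\ldots,g_m)$ with linear $g_i$. Their $k$ is exponential in $(d/\eps)^{O(d)}$, and it also grows with $m$ and with the coefficients of $G$. Diakonikolas, Kane and Nelson~\cite{DKN} handled all quadratics, with $k=\tilde O(\eps^{-9})$ on the cube and $k=O(\eps^{-8})$ for Gaussians. Kane~\cite{Kane11} reached every degree, with $k=O_d(\eps^{-2^{O(d)}})$ for Gaussians, and discussed the extension to the cube. To our knowledge, no bound with an exponent independent of $d$ was known in either setting.

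Our main theorem removes the structural assumption of~\cite{BLY} and gives the optimal exponent in every degree.

\begin{thm}\label{thm:main}
Every degree-$d$ PTF on $\{-1,1\}^n$ is $\eps$-fooled by $k$-wise independence for
$$k=2^{O(d)}\cdot\eps^{-2}\log^3(1/\eps).$$
\end{thm}

The construction of~\cite{ABI} turns this into an explicit pseudorandom generator with seed length $2^{O(d)}\eps^{-2}\log^3(1/\eps)\log n$.

\paragraph{Polynomial dependence on the degree.}
The factor $2^{O(d)}$ is needed in our proof only for polynomials that are often far smaller than their norm.

\begin{dfn}
Let $W\ge1$. A nonzero polynomial $p$ is \emph{$(W,\eps)$-anti-concentrated} if $\Pr[\,|p|<\|p\|_2/W\,]\le\eps$.
\end{dfn}

\begin{thm}\label{thm:anti}
Let $p$ be a $(W,\eps)$-anti-concentrated degree-$d$ polynomial on $\{-1,1\}^n$. Then $k$-wise independence $9\eps$-fools $\sgn(p)$ for
$$k=O(d^2L^3/\eps^2),\qquad\text{where } L=\ln W+d\ln(2d/\eps).$$
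\end{thm}

The bound is polylogarithmic in $W$, which makes the hypothesis easy to meet. Here are three applications.

\begin{cor}\label{cor:int}
If a degree-$d$ polynomial $p$ has integer coefficients whose absolute values sum to at most $W\ge 1$, then $k$-wise independence $\eps$-fools $\sgn(p)$ for $k=O(d^2L^3/\eps^2)$, with $L$ as above.
\end{cor}

\begin{cor}\label{cor:ac0}
A majority of $s\ge4$ $\mathrm{AC}^0$ circuits, each of size at most $s$ and depth at most $D$, is $\eps$-fooled by $k$-wise independence for $k=(\log s)^{O(D)}\eps^{-2}\log^{O(1)}(1/\eps)$.
\end{cor}

\begin{thm}\label{thm:gauss}
There is $k=O(d^5\eps^{-2}\log^3(d/\eps))$ with the following property. If a distribution $\mu$ on $\R^n$ has the same moments as the standard Gaussian $\mathcal N$ up to total degree $k$, then every real degree-$d$ polynomial $p$ satisfies
$$\big|\Pr_\mu[p\ge0]-\Pr_{\mathcal N}[p\ge0]\big|\le\eps.$$
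\end{thm}

Theorem~\ref{thm:gauss} covers $k$-wise independent Gaussians. It replaces the doubly exponential dependence on $d$ in~\cite{Kane11} by a polynomial one.

\subsection{Tools}

\paragraph{Approximate inverses.}
Rather than approximating $\sgn(p)$, we approximate $1/q$ for $q=p+\ii\eta$. Suppose that $g$ is a low-degree polynomial and that $u=1-qg$ has small $L_2$ norm. At every point, $1/q$ differs from the polynomial $g(1+u)$ by at most $|u|^2/\eta$, and this error bound is again a polynomial. So bounded independence nearly determines $\E[1/q]$, and integrating over $\eta$ recovers $\E[\sgn p]$. This is the Stieltjes transform approach to the classical moment problem. The new ingredient is Lemma~\ref{lem:inverse}, which supplies $g$.

\paragraph{Counting dimensions on a random subcube.}
Let $V_r$ denote the polynomials of degree at most $r$. On an $m$-dimensional cube, with $r$ a little below $m/2$, the subspace $qV_{r-d}$ fills almost all of $V_r$. Counts of this kind go back to Smolensky~\cite{Smo}. The same subspace is used to bound the total influence of rational functions in an argument found by GPT-6 Pro and presented by Grebennikov~\cite{Gre}. Related ideas underlie the recent proof of the asymptotic Gotsman--Linial conjecture~\cite{OAI}. Those results control Fourier tails. We need to control $1-qg$, where the error of $g$ is amplified wherever $q$ is large. To do so, we restrict the optimal residual to a random subcube, obtained by bucketing the variables as in Peres~\cite{Per}, and choose $r$ so that $V_r$ is an exponentially small part of the whole space.

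\paragraph{Decision trees.}
For Theorem~\ref{thm:main} we show that fixing $\tilde O_d(\eps^{-2})$ variables adaptively makes any polynomial anti-concentrated. The scheme is that of the regularity lemmas in~\cite{BLY,DSTW,HKM}, and our potential function adapts the quantity $V_\alpha$ of~\cite{BLY}. Those lemmas are normally combined with the invariance principle, which would cost $\eps^{-\Omega(d)}$. We instead deduce anti-concentration from a sensitivity bound, following an idea of Meka, Nguyen and Vu~\cite{MNV} (see also~\cite{Gre}).

\subsection{Towards polynomial dependence for all PTFs}

We do not prove that $k=\mathrm{poly}(d/\eps)$ suffices on the cube for arbitrary coefficients. The obstacle is that an approximate inverse need not have degree $\mathrm{poly}(d)$.

To see this, let $T_1,\ldots,T_{2^d}$ be $0/1$-valued ANDs of disjoint $d$-sets of variables, and let $q=1+w\sum_jT_j$. Suppose that for arbitrarily large $w$ some $g$ of degree at most $K$ has $\|1-qg\|_2^2\le1/5$. A limit point $g^*$ of these polynomials vanishes whenever some $T_j=1$. It is nonzero at some $x$, because all the $T_j$ vanish with probability at least $1/4$. Now let one bit per block choose between the values of $x$ and the values satisfying $T_j$. This turns $g^*$ into a nonzero multiple of an AND of $2^d$ bits, so $K\ge2^d$. The example limits our method, but it is not a lower bound for fooling.

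\subsection{More related work}

Other generators for PTFs use more than bounded independence. On the cube, Meka and Zuckerman~\cite{MZ} obtained seed length $2^{O(d)}\eps^{-8d-3}\log n$, and Kane~\cite{Kane12} improved this to $O_{c,d}(\eps^{-11-c}\log n)$ for every $c>0$. For fixed $d\ge3$, Theorem~\ref{thm:main} improves the best dependence on $\eps$ that we know of among seeds of length $O_{d,\eps}(\log n)$. Shorter seeds are known for $d\le2$~\cite{GKM,KR}.

In Gaussian space, sums of many independent $k$-wise independent vectors give seed length $\mathrm{poly}(d/\eps)\log n$~\cite{KM,OSTK}. These results say nothing about a single arbitrary $k$-wise independent vector. Slot, Tiegel and Wiedmer~\cite{STW} extended~\cite{Kane11} to approximate moment matching. Klivans, Stavropoulos and Vasilyan~\cite{KSV} obtained low-degree sandwiching polynomials for concepts that depend on few linear forms, with bounds that grow with the number of forms.

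Section~\ref{sec:prelim} lists the standard facts we use. Section~\ref{sec:anti} constructs approximate inverses and treats anti-concentrated polynomials. Section~\ref{sec:tree} proves Theorem~\ref{thm:main}. We make no effort to optimize constants.

\section{Preliminaries}\label{sec:prelim}

We write $f=\sum_S\hat f(S)\prod_{i\in S}x_i$ and $\|f\|_a=(\E|f|^a)^{1/a}$. Expectations on the cube are uniform unless indicated, and ``degree-$d$'' means degree at most $d$. Polynomials may have complex coefficients, except those whose sign we take. We fix the notation
$$\kappa=9^{-d}/4.$$

\subsection{$k$-wise independence and decision trees}

A distribution is $k$-wise independent if every set of at most $k$ coordinates is uniform. It then gives each degree-$k$ polynomial its uniform expectation. A random leaf of a decision tree is the leaf reached by a uniform input.

\begin{clm}[\cite{BLY}]\label{clm:leaves}
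Let $\mathcal T$ be a decision tree of depth $t$. Suppose that, with probability at least $1-\eps'$, the restriction of $h$ to a random leaf is $\eps$-fooled by $k$-wise independence. Then $h$ is $(\eps+\eps')$-fooled by $(k+t)$-wise independence.
\end{clm}

\begin{proof}
A $(k+t)$-wise independent distribution reaches each leaf with the uniform probability. Conditioned on the leaf, it is $k$-wise independent on the free variables. Average over the leaves.
\end{proof}

\subsection{Hypercontractivity and anti-concentration}

\begin{lem}[see {\cite[Chapter 9]{OD}}]\label{lem:hc}
The following hold on the cube.
\begin{enumerate}
\item If $f$ has degree $D$ and $a\ge2$, then $\|f\|_a\le(a-1)^{D/2}\|f\|_2$.
\item If $M$ is a sum of squares of real degree-$d$ polynomials, then $\Pr[M\ge\E[M]/2]\ge\kappa$.
\item If $f$ is the indicator of a set of density $\theta$, then $\sum_S3^{-|S|}\hat f(S)^2\le\theta^{3/2}$.
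\end{enumerate}
\end{lem}

Item 1 extends from real to complex $f$ because $\|f\|_a^2\le\|\mathrm{Re}\,f\|_a^2+\|\mathrm{Im}\,f\|_a^2$. For item 2, item 1 and the triangle inequality give $\|M\|_2\le3^d\E[M]$, and the Paley--Zygmund inequality applies. Item 3 is the small-set expansion theorem.

\begin{lem}[Carbery and Wright~\cite{CW}]\label{lem:cw}
Every nonzero real degree-$d$ polynomial satisfies $\Pr_{\mathcal N}[\,|p|\le\alpha\|p\|_2\,]=O(d\alpha^{1/d})$ for all $\alpha>0$, where the norm is Gaussian.
\end{lem}

\subsection{Hamming balls}

\begin{clm}\label{clm:ball}
Let $\lambda\ge1$, $m\ge2^{12}d^2\lambda$ and $r=\lfloor m/2-\sqrt{\lambda m/2}\rfloor$. Write $N_j=\sum_{i\le j}\binom mi$. Then $r\ge d$, and
$$N_r\le e^{-\lambda}2^m,\qquad N_r-N_{r-d}\le16d\sqrt{\lambda/m}\cdot N_r.$$
\end{clm}

\begin{proof}
The first estimate is Hoeffding's inequality. Put $s=\sqrt{\lambda m}$ and $\ell=\lfloor m/(8s)\rfloor$. We have $d\le s/64$, $\ell\le s/8$ and $s\le m/64$. In particular $r\ge d$.

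Fix $r-d<i\le r$. Every $j\in[i-\ell,i]$ satisfies $j\ge m/2-s+1$, so
$$\binom m{j-1}\Big/\binom mj=\frac j{m-j+1}\ge1-\frac{4s}m.$$
Since $4s\ell/m\le1/2$, all $\ell+1$ of the numbers $\binom mj$ are at least $\frac12\binom mi$. Hence $N_r\ge\frac m{16s}\binom mi$. Sum over the $d$ values of $i$.
\end{proof}

\section{Fooling anti-concentrated polynomials}\label{sec:anti}

This section proves Theorems~\ref{thm:anti} and~\ref{thm:gauss} and the two corollaries. The main lemma is the following.

\begin{lem}\label{lem:inverse}
For $A\ge1$ and $0<\delta\le1/2$ there is an integer
$$K=K(d,A,\delta)=O\Big(\frac{d^2}{\delta^2}\big(\ln A+d\ln(2d/\delta)\big)\Big)$$
with the following property. If $q$ is a complex degree-$d$ polynomial on $\{-1,1\}^n$ and $\|q\|_2<A\cdot\inf|q|$, then some degree-$K$ polynomial $g$ satisfies
$$\|1-qg\|_2^2\le\delta.$$
The same holds on $\R^n$ with the standard Gaussian measure.
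\end{lem}

We defer its proof to Subsection~\ref{sub:inverse}. The next lemma passes from inverses to signs.

\begin{lem}\label{lem:sign}
Let $\gamma$ be $U$ or $\mathcal N$, and let $p$ be a real degree-$d$ polynomial that is $(W,\eps)$-anti-concentrated under $\gamma$. There is $k=O(d^2L^3/\eps^2)$, with $L=\ln W+d\ln(2d/\eps)$, such that every distribution $\mu$ on the same space that matches the moments of $\gamma$ up to degree $k$ satisfies
$$\big|\Pr_\mu[p\ge0]-\Pr_\gamma[p\ge0]\big|\le9\eps.$$
\end{lem}

\begin{proof}
Normalize so that $\E_\gamma[p^2]=1$, and set
$$a=\frac{\eps^2}W,\qquad t=\frac\eps W,\qquad b=\frac1\eps,\qquad\delta=\frac\eps{\ln(b/a)}\le\eps.$$
Let $K=K(d,2/a,\delta)$ and $k=2K+2d$. We have $\ln(2/a)\le2L$ and $\ln(b/a)\le3L$. Also $d\ln(3L)=d\ln(3d)+d\ln(L/d)=O(L)$. Together these give $k=O(d^2L^3/\eps^2)$.

Fix $\eta\in[a,b]$ and let $q=p+\ii\eta$. Then $|q|\ge\eta$ everywhere and $\|q\|_2<1+\eta\le2\eta/a$. Take $g$ from Lemma~\ref{lem:inverse} and put $u=1-qg$. At every point,
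$$\Big|\frac1q-g(1+u)\Big|=\Big|\frac{u^2}q\Big|\le\frac{|u|^2}\eta.$$
The polynomials $g(1+u)$ and $|u|^2$ have degree at most $k$, so each has the same expectation under $\mu$ and $\gamma$. Therefore
\begin{equation}\label{eq:res}
\Big|\E_\mu\frac{p-\ii\eta}{p^2+\eta^2}-\E_\gamma\frac{p-\ii\eta}{p^2+\eta^2}\Big|\le\frac{2\delta}\eta\qquad\text{for all }\eta\in[a,b].
\end{equation}

Define
$$F(v)=\frac2\pi\int_a^b\frac v{v^2+\eta^2}\,d\eta,\qquad J(v)=\frac{t^2}{v^2+t^2}.$$
Integrating the real part of~\eqref{eq:res} gives
$$|\E_\mu F(p)-\E_\gamma F(p)|\le\tfrac4\pi\delta\ln(b/a)\le2\eps.$$
Anti-concentration gives $\E_\gamma J(p)\le\eps+(tW)^2\le2\eps$. The imaginary part of~\eqref{eq:res} at $\eta=t$ then gives $\E_\mu J(p)\le2\eps+2\delta\le4\eps$.

It remains to compare $F$ with $\sgn$. For $v\ne0$, extending the integral to $(0,\infty)$ yields exactly $\sgn(v)$, and the added parts contribute at most $a/|v|+|v|/b$. For $|v|<t$, including $v=0$, we use instead $|\sgn(v)-F(v)|\le1\le2J(v)$. So for all $v$,
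$$|\sgn(v)-F(v)|\le\eps+\eps|v|+2J(v).$$
Under both distributions $\E|p|\le(\E p^2)^{1/2}=1$. The expectation of the last bound at $v=p(x)$ is therefore at most $6\eps$ under $\gamma$ and at most $10\eps$ under $\mu$. Thus $|\E_\mu\sgn(p)-\E_\gamma\sgn(p)|\le18\eps$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:anti} and~\ref{thm:gauss}]
Theorem~\ref{thm:anti} is the case $\gamma=U$. By Lemma~\ref{lem:cw}, every nonzero degree-$d$ polynomial is $(W,\eps/9)$-anti-concentrated under $\mathcal N$ for some $W=O(d/\eps)^d$. Lemma~\ref{lem:sign} then applies with $L=O(d\log(d/\eps))$ and gives Theorem~\ref{thm:gauss}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:int}]
The polynomial $2p+1$ has the same sign as $p$, has absolute value at least $1$ everywhere, and has norm at most $3W$. Apply Theorem~\ref{thm:anti} with $\eps/9$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ac0}]
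We use probabilistic polynomials, in the form given by Harsha and Srinivasan~\cite{HS}. For a circuit $C$ of size $s$ and depth $D$, and any $\xi\in(0,1/2]$, there is a random real polynomial that equals $C(x)\in\{0,1\}$ with probability at least $1-\xi$ at each fixed $x$. Its degree is at most $\Delta$ and its absolute value on the cube is at most $e^\Delta$, where $\Delta=(\log s)^{O(D)}\log(1/\xi)$.

Let $\eps'=\eps/20$ and $\xi=\eps'/s$, and take such polynomials $P_1,\ldots,P_s$ for the given circuits $C_1,\ldots,C_s$. Fix a $k$-wise independent $\mu$. As in Braverman~\cite{Bra}, we choose the polynomials to suit $\mu$ and $U$ at once. By averaging, they can be fixed so that the event $\mathcal E=\{\exists i:P_i\ne C_i\}$ has $\Pr_\mu[\mathcal E]+\Pr_U[\mathcal E]\le2\eps'$.

Put $p=\sum_iP_i-\lceil s/2\rceil+1/2$. Outside $\mathcal E$, the sign of $p$ computes the majority and $|p|\ge1/2$. So $p$ is $(W,2\eps')$-anti-concentrated with $\ln W=O(\Delta)$. By Theorem~\ref{thm:anti}, the total error is at most $18\eps'+2\eps'=\eps$ for $k=O(\Delta^5\eps^{-2}\log^3(\Delta/\eps))$.
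\end{proof}

\subsection{Proof of Lemma~\ref{lem:inverse}}\label{sub:inverse}

We begin with the cube. Scale $q$ so that $\min|q|=1$ and $\|q\|_2<A$. For a large absolute constant $C$, set
$$\lambda=C\big(\ln A+d\ln(2d/\delta)\big),\qquad m=\lceil2^{12}d^2\lambda/\delta^2\rceil,\qquad K=2m.$$
Take $r$ from Claim~\ref{clm:ball}, and write $N=N_r$ and $\theta=N/2^m$. The claim gives
\begin{equation}\label{eq:count}
\theta\le e^{-\lambda},\qquad N-N_{r-d}\le\delta N/4.
\end{equation}

\paragraph{The residual.}
Let $qg$ be the orthogonal projection of the constant $1$ onto the space $\{qf:\deg f\le K\}$. Put
$$u=1-qg,\qquad\beta=\|u\|_2^2,\qquad\psi=\bar qu.$$
We must show that $\beta\le\delta$. Since $u$ is orthogonal to that space,
\begin{equation}\label{eq:orth}
\E[u]=\beta,\qquad\hat\psi(S)=0\quad\text{for all }|S|\le K.
\end{equation}
The degree of $u$ is at most $D=K+d\le3m$. H\"older's inequality and item 1 of Lemma~\ref{lem:hc} give
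\begin{equation}\label{eq:psi}
\|\psi\|_2\le\|q\|_{2D+2}\,\|u\|_{2+2/D}\le(7m)^{d/2}A\cdot e\sqrt\beta.
\end{equation}

\paragraph{A random subcube.}
Choose $z\in\{-1,1\}^n$ uniformly. Independently for each $i\in[n]$, choose a label $\pi(i)$ that equals $0$ with probability $1/2$ and each of $1,\ldots,m$ with probability $1/(2m)$. For $y\in\{-1,1\}^m$ define
$$x(y)_i=z_i\,y_{\pi(i)},\qquad\text{where }y_0=1.$$
For each fixed $y$, the point $x(y)$ is uniform. If $y,y'$ are at Hamming distance $t$, then averaging over $z$ and $\pi$ gives
\begin{equation}\label{eq:corr}
\E\big[\psi(x(y))\overline{\psi(x(y'))}\big]=\sum_S|\hat\psi(S)|^2(1-t/m)^{|S|}\le3^{-t}\|\psi\|_2^2.
\end{equation}
The inequality holds because, by~\eqref{eq:orth}, only sets with $|S|>2m$ contribute.

Consider the space of complex functions of $y$, with matrices indexed by $\{-1,1\}^m$. Let $V_j$ be the subspace of degree-$j$ polynomials in $y$, and let $P$ be the orthogonal projection onto $V_r$. Its entries are
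$$P_{y,y'}=2^{-m}\sum_{|T|\le r}\prod_{b\in T}y_by'_b.$$
Thus $P_{y,y}=\theta$. Moreover, $P_{y,y'}$ is the Fourier coefficient, at the set $\{b:y_b\ne y'_b\}$, of the indicator of a Hamming ball of density $\theta$. Item 3 of Lemma~\ref{lem:hc} therefore gives
\begin{equation}\label{eq:sse}
\sum_{y,y'}P_{y,y'}^2\,3^{-\mathrm{dist}(y,y')}\le2^m\theta^{3/2}=N\theta^{1/2}.
\end{equation}

For a function $f$ on $\{-1,1\}^n$, let $M_f$ be the random diagonal matrix with entries $f(x(y))$. Write $Q=M_{\bar q}$. The function $\bar q(x(y))$ has degree at most $d$ in $y$ and absolute value at least $1$. So $Q$ is invertible, $Q^{-1}$ has operator norm at most $1$, and $QV_{r-d}$ is a subspace of $V_r$ of dimension $N_{r-d}$. Let $\Pi$ be the orthogonal projection onto $QV_{r-d}$.

\paragraph{The trace.}
Because $P$ has constant diagonal, \eqref{eq:orth} implies
\begin{equation}\label{eq:trace}
N\beta=\E\tr(PM_u)=\E\tr\big((P-\Pi)M_u\big)+\E\tr(\Pi M_u).
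\end{equation}
We bound the two terms separately.

The matrix $P-\Pi$ is an orthogonal projection. Its diagonal entries lie in $[0,\theta]$, and by~\eqref{eq:count} they sum to at most $\delta N/4$. By Cauchy--Schwarz,
$$\E\big|\tr\big((P-\Pi)M_u\big)\big|\le\Big(\frac{\delta N}4\Big)^{1/2}\Big(\theta\sum_y\E|u(x(y))|^2\Big)^{1/2}=\frac N2\sqrt{\delta\beta}.$$

For the second term, note that $M_u=M_\psi Q^{-1}$ and $\Pi=\Pi P$. The range of $Q^{-1}\Pi$ is $V_{r-d}$, so also $Q^{-1}\Pi=PQ^{-1}\Pi$. Writing $\|\cdot\|_F$ for the Frobenius norm, we get
$$|\tr(\Pi M_u)|=|\tr(\Pi M_\psi Q^{-1}\Pi)|=\big|\tr\big((PM_\psi P)(Q^{-1}\Pi)\big)\big|\le\|PM_\psi P\|_F\sqrt N.$$
By~\eqref{eq:corr} and~\eqref{eq:sse},
$$\E\|PM_\psi P\|_F^2=\sum_{y,y'}P_{y,y'}^2\,\E\big[\psi(x(y))\overline{\psi(x(y'))}\big]\le N\theta^{1/2}\|\psi\|_2^2.$$
Hence $\E|\tr(\Pi M_u)|\le N\theta^{1/4}\|\psi\|_2$.

We may assume $\beta>0$. Substitute both bounds and~\eqref{eq:psi} into~\eqref{eq:trace}, and divide by $N\sqrt\beta$:
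$$\sqrt\beta\le\tfrac12\sqrt\delta+e^{1-\lambda/4}(7m)^{d/2}A.$$
Since $\ln(\lambda/d)\le\lambda/(4d)+1$, we have $\frac d2\ln(7m)\le\lambda/8+O(d\ln(2d/\delta))$, with a constant that does not depend on $C$. For $C$ large enough the second summand is thus at most $\frac12\sqrt\delta$. This proves $\beta\le\delta$.

\paragraph{The Gaussian case.}
Let $q$ be a polynomial on $\R^n$ satisfying the hypothesis. For an integer $M$, put $X_i=M^{-1/2}\sum_{j\le M}x_{ij}$, where the $x_{ij}$ are independent uniform signs. As $M\to\infty$, all moments of $X$ converge to those of $\mathcal N$. For large $M$, the polynomial $q(X)$ therefore satisfies the hypothesis on $\{-1,1\}^{nM}$, with the same $A$.

Let $g_M$ be the optimal degree-$K$ polynomial found above. It is unique, so it is invariant under permutations of each block $(x_{ij})_{j\le M}$. The $\ell$-th elementary symmetric polynomial of a set of signs is a degree-$\ell$ polynomial in their sum. Hence $g_M$ is a degree-$K$ polynomial in $X$.

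Since $qg_M$ is a projection of $1$, we have $\E|g_M(X)|^2\le(\inf|q|)^{-2}$. The Gram matrix of the monomials of degree at most $K$ in $X$ converges to the Gaussian one, which is positive definite. So the coefficients of $g_M$ stay bounded. Any subsequential limit $g$ satisfies $\E_{\mathcal N}|1-qg|^2\le\delta$. \qed

\section{From partial assignments to general polynomials}\label{sec:tree}

We now show that a shallow decision tree makes any polynomial anti-concentrated.

\begin{lem}\label{lem:tree}
Let $p$ be a real degree-$d$ polynomial with no zeros on $\{-1,1\}^n$. There is a decision tree of depth $2^{O(d)}\eps^{-2}\log^3(1/\eps)$ such that, with probability at least $1-\eps$, the restriction of $p$ to a random leaf is $(W,\eps)$-anti-concentrated, where
$$\ln W=O\big(d^2(d+\log(1/\eps))\big).$$
\end{lem}

The lemma is proved in Subsection~\ref{sub:tree}. We first deduce the main theorem.

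\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h=\sgn(p)$. Adding a small positive constant to $p$ leaves $h$ unchanged and removes all zeros. Take the tree of Lemma~\ref{lem:tree}. By Theorem~\ref{thm:anti}, at a random leaf the restriction of $h$ is, with probability at least $1-\eps$, $9\eps$-fooled by $k$-wise independence for $k=d^{O(1)}\eps^{-2}\log^3(1/\eps)$. Claim~\ref{clm:leaves} adds the depth of the tree to $k$ and gives error $10\eps$. Replace $\eps$ by $\eps/10$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:tree}}\label{sub:tree}

There are three steps. We show that a polynomial is rarely small if many disjoint blocks of variables each carry some of its top-degree weight. We then find a set of variables whose random assignment gives anti-concentration with probability $2^{-O(d)}$. Finally we repeat this to amplify the probability.

\begin{lem}\label{lem:small}
Let $1\le j\le d$, and let $f$ be a real degree-$j$ polynomial with $\|f\|_2\le1$. Let $B_1,\ldots,B_t$ be disjoint sets of variables, and let $s>0$ satisfy
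$$\sum_{S\subseteq B_b,\ |S|=j}\hat f(S)^2\ge s^2\qquad\text{for every }b.$$
Let $0<\eta\le1$, $A\ge2/\eta$ and $0<\delta\le1/2$. If $t\ge8K(d,A,\delta)/\kappa$, then
$$\Pr[\,|f|\le\eta\,]\le16\big(\delta/\kappa+\eta^2/s^2\big).$$
\end{lem}

\begin{proof}
Put $q=f+\ii\eta$, $R=\eta/q$, $\beta=\|R\|_2^2$ and $K=K(d,A,\delta)$. Take $g$ from Lemma~\ref{lem:inverse}. Since $|R|\le1$, we have $|R-\eta g|\le|1-qg|$, and so $\sum_{|S|>K}|\hat R(S)|^2\le\delta$.

Choose $x$ and $b$ uniformly, and obtain $y$ from $x$ by resampling the variables in $B_b$. A set $S$ meets at most $|S|$ blocks, so
$$\E|R(x)-R(y)|^2=2\sum_S|\hat R(S)|^2\Pr_b[S\cap B_b\ne\emptyset]\le\frac{2K}t\beta+2\delta\le\frac\kappa4\beta+2\delta.$$

Now fix $x$ and $b$. Fixing the variables outside $B_b$ does not change the degree-$j$ coefficients inside $B_b$, so $\E_y[f(y)^2]\ge s^2$. By item 2 of Lemma~\ref{lem:hc}, with probability at least $\kappa$ we have $f(y)^2\ge s^2/2$, and then $|R(y)|^2\le2\eta^2/s^2$. As $|R(x)-R(y)|^2\ge\frac12|R(x)|^2-|R(y)|^2$, this gives
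$$\E|R(x)-R(y)|^2\ge\kappa\big(\beta/2-2\eta^2/s^2\big).$$
The two estimates imply $\beta\le8\delta/\kappa+8\eta^2/s^2$. Finally, $|f|\le\eta$ implies $|R|^2\ge1/2$, so $\Pr[|f|\le\eta]\le2\beta$.
\end{proof}

For the rest of the section, let $C$ be a large absolute constant and let $m\ge3$ be the least integer with
$$m/\ln m\ge Cd^4\kappa^{-4}\eps^{-2}.$$
Then $m=2^{O(d)}\eps^{-2}\log(1/\eps)$. Set $W=m^{6d^2}$.

\begin{lem}\label{lem:round}
For every nonzero real degree-$d$ polynomial $p$ there is a set $H$ of $O(d^4m\ln m)$ variables with the following property. For uniform $z\in\{-1,1\}^H$, the restriction $p|_z$ is $(W,\eps)$-anti-concentrated with probability at least $\kappa/4$.
\end{lem}

\begin{proof}
Normalize so that $\|p\|_2=1$, and put
$$\Lambda=m^{2d+3},\qquad\omega=\frac1{4dm},\qquad\tau=\frac\omega{d+1}.$$

\emph{Choosing $H$.} Consider the potential
$$\Phi(H)=\sum_S\hat p(S)^2\Lambda^{|S\setminus H|}\in[1,\Lambda^d].$$
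Start with $H=\emptyset$. As long as there is $i\notin H$ such that the sets $S\ni i$ contribute more than $\tau\Phi(H)$, add $i$ to $H$. Each step multiplies $\Phi$ by at most $1-\tau/2$. The process therefore stops with $|H|\le2d\tau^{-1}\ln\Lambda=O(d^4m\ln m)$.

Call $|S\setminus H|$ the \emph{level} of $S$, and call $\hat p(S)^2$ its \emph{mass}. Let $\sigma_j^2$ be the total mass at level $j$. Choose $j$ maximizing $\Lambda^j\sigma_j^2$, and write $\sigma=\sigma_j$. Split $p=p_0+p_1$, where $p_1$ consists of the monomials of level greater than $j$. Since $\Lambda^j\sigma^2\ge\Phi(H)/(d+1)$ and $j$ is a maximizer,
\begin{equation}\label{eq:levels}
\sigma^2\ge\frac{\Lambda^{-d}}{d+1},\qquad\|p_1\|_2^2\le\frac{2\sigma^2}\Lambda.
\end{equation}
For $i\notin H$, let $w_i$ be the mass of the level-$j$ sets that contain $i$. The stopping rule gives $w_i\le\tau\Phi(H)\Lambda^{-j}\le\omega\sigma^2$.

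\emph{Finding blocks.} Suppose $j\ge1$. We have $\sum_iw_i\le d\sigma^2$. So the variables outside $H$ can be partitioned into at most $d/\omega+1\le m^2$ groups, each with total $w_i$ at most $2\omega\sigma^2$.

We choose disjoint blocks $B_1,\ldots,B_m$ one at a time, each a union of at most $d$ groups. At any stage, the level-$j$ sets that meet an earlier block have mass at most $md\cdot2\omega\sigma^2=\sigma^2/2$. Every other level-$j$ set meets between $1$ and $d$ groups, all unused, and there are at most $m^{2d}$ possible collections of such groups. By pigeonhole we can choose the next block so that
\begin{equation}\label{eq:block}
\sum_{S\setminus H\subseteq B_b,\ |S\setminus H|=j}\hat p(S)^2\ge\frac{\sigma^2}{2m^{2d}}.
\end{equation}

\emph{Assigning $H$.} Still assuming $j\ge1$, let $M_b(z)$ be the sum of the squared degree-$j$ coefficients of $p_0|_z$ inside $B_b$. This is a sum of squares of degree-$d$ polynomials in $z$, and its mean is the left side of~\eqref{eq:block}. By item 2 of Lemma~\ref{lem:hc}, each $b$ has $M_b(z)\ge\sigma^2/(4m^{2d})$ with probability at least $\kappa$. So with probability at least $\kappa/2$, at least $\kappa m/2$ blocks satisfy this bound. Call such a $z$ \emph{rich}.

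If $j=0$, then $p_0$ depends only on $z$ and $\E[p_0^2]=\sigma^2$. In this case call $z$ rich if $p_0(z)^2\ge\sigma^2/2$, which has probability at least $\kappa$.

By Markov's inequality and~\eqref{eq:levels}, each of the bounds
\begin{equation}\label{eq:markov}
\|p|_z\|_2^2\le\frac8\kappa,\qquad\|p_1|_z\|_2^2\le\frac{16\sigma^2}{\kappa\Lambda}
\end{equation}
fails with probability at most $\kappa/8$. So with probability at least $\kappa/4$, the assignment $z$ is rich and satisfies~\eqref{eq:markov}. Fix such a $z$. The polynomials $p_0|_z$ and $p_1|_z$ are orthogonal, so $\|p_0|_z\|_2\le\|p|_z\|_2\le\sqrt m$.

\emph{Anti-concentration.} Put $\eta_0=\sigma m^{-d-1}$. By~\eqref{eq:levels}, $2\sqrt m/\eta_0\le W$. We claim that
\begin{equation}\label{eq:p0}
\Pr\big[\,\big|p_0|_z\big|\le\eta_0\,\big]\le\eps/2.
\end{equation}
For $j=0$ the probability is zero. For $j\ge1$ apply Lemma~\ref{lem:small} to $f=p_0|_z/\sqrt m$, with
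$$\eta=\frac{\eta_0}{\sqrt m},\qquad s^2=\frac{\sigma^2}{4m^{2d+1}},\qquad A=W,\qquad\delta=\frac{\kappa\eps}{64}.$$
Here $K(d,W,\delta)=O(d^4\kappa^{-2}\eps^{-2}\ln m)$, with a constant that does not depend on $C$. For $C$ large enough we thus have $\kappa m/2\ge8K(d,W,\delta)/\kappa$, so there are enough blocks. The lemma bounds the probability by $\eps/4+64/m^2\le\eps/2$, which proves~\eqref{eq:p0}.

By~\eqref{eq:markov} and Markov's inequality,
$$\Pr\big[\,\big|p_1|_z\big|\ge\eta_0/2\,\big]\le\frac{64\sigma^2}{\kappa\Lambda\eta_0^2}=\frac{64}{\kappa m}\le\frac\eps2.$$
Together with~\eqref{eq:p0}, this shows that $\big|p|_z\big|\ge\eta_0/2\ge\|p|_z\|_2/W$ with probability at least $1-\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
Build the tree in rounds. In each round, consider every leaf at which the restriction of $p$ is not yet $(W,\eps)$-anti-concentrated. This restriction is nonzero because $p$ has no zeros, so we may query the set $H$ that Lemma~\ref{lem:round} provides for it. A random path finishes in each round with conditional probability at least $\kappa/4$. After $\lceil4\kappa^{-1}\ln(1/\eps)\rceil$ rounds, it is unfinished with probability at most $\eps$. The depth is
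$$O\big(\kappa^{-1}\log(1/\eps)\cdot d^4m\ln m\big)=2^{O(d)}\eps^{-2}\log^3(1/\eps),$$
and $\ln W=6d^2\ln m=O(d^2(d+\log(1/\eps)))$.
\end{proof}

\end{document}
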